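# The Breuil–Mézard conjecture in unbounded weight

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the crystalline geometric Breuil–Mézard conjecture for $\mathrm{GL}_n$ over every $p$-adic field and in every regular weight, with no genericity hypothesis. For $n=2$ and $p>2$ we prove the full conjecture, for all potentially semistable types over every $p$-adic field. We obtain a modularity lifting theorem over totally real fields whose only condition at $p$ is that the representation be de Rham with distinct Hodge–Tate weights.

## 1. Introduction

Let $K/\mathbf Q_p$ be finite, with ramification index $e$ and residue field $k$ of size $q=p^f$. Let $\Lambda/\mathbf Q_p$ be a large finite extension, with integers $\mathcal O$, uniformizer $\varpi$ and residue field $\mathbf F$. The letter $\kappa$ runs over embeddings $K\to\Lambda$. The cyclotomic character has Hodge–Tate weight $+1$.

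Let $R$ be the universal lifting ring of $\bar r:G_K\to \mathrm{GL}_n(\mathbf F)$. For $*\in\{\mathrm{cr},\mathrm{ss}\}$, let $R^{\mu,\tau,*}$ be Kisin's potentially crystalline or potentially semistable quotient with weights $\mu=(\mu_\kappa)$ and inertial type $\tau$. We omit $\tau$ when it is trivial. Put
$$\mu_0=(n-1,\dots,1,0)_\kappa,\qquad \delta=[K:\mathbf Q_p]\,n(n-1)/2 .$$
For dominant $\lambda=(\lambda_\kappa)$, let $Z^*(\lambda)$ be the $(n^2+\delta)$-dimensional cycle of $\operatorname{Spec}R^{\lambda+\mu_0,*}/\varpi$. Let $V_\lambda$ be the algebraic representation of $\mathrm{GL}_n(\mathcal O_K)$ of highest weight $\lambda$. A bar denotes semisimplified reduction.

**Theorem A.** *Let $p,K,n,\bar r$ and $*$ be arbitrary. There are unique cycles $Z^*_\sigma$, indexed by the irreducible $\mathbf F$-representations $\sigma$ of $\mathrm{GL}_n(k)$, such that for every dominant $\lambda$*
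$$Z^*(\lambda)=\sum_\sigma[\overline V_\lambda:\sigma]\,Z^*_\sigma .$$

Relations between cycles on the Emerton–Gee stack can be checked on versal rings, so the same statement holds there. For $*=\mathrm{cr}$ it is the crystalline case of [EG, Conjecture 8.2.2].

For $n=2$, let $\sigma^*(\tau)$ be the representation of $\mathrm{GL}_2(\mathcal O_K)$ attached to $\tau$ by the inertial Langlands correspondence, with uniformizers corresponding to geometric Frobenius elements. Thus $\sigma^{\rm cr}(\chi\oplus\chi)=\chi\circ\det$ and $\sigma^{\rm ss}(\chi\oplus\chi)=\mathrm{St}\otimes\chi\circ\det$. Write $\mathrm{HS}$ for Hilbert–Samuel multiplicity. For $p>2$, Gee and Kisin [GK] constructed an additive function $\beta_{\bar r}\ge0$ on $\mathbf F$-representations of $\mathrm{GL}_2(k)$ satisfying the next formula when $\lambda=0$ and $*=\mathrm{cr}$.

**Theorem B.** *Let $n=2$ and $p>2$. For all $K,\bar r,\lambda,\tau$ and $*$,*
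$$\mathrm{HS}(R^{\lambda+\mu_0,\tau,*}/\varpi)=\beta_{\bar r}\big(\overline{\sigma^*(\tau)\otimes V_\lambda}\big).$$

The geometric form follows by [EG, §8.3].

**Theorem C.** *Let $p>2$ and let $F$ be totally real. Let $\rho:G_F\to\mathrm{GL}_2(\overline{\mathbf Q}_p)$ be continuous, unramified almost everywhere, and de Rham with distinct labelled Hodge–Tate weights at every $v\mid p$. Suppose that $\bar\rho$ is modular and $\bar\rho|_{G_{F(\zeta_p)}}$ is irreducible. If $p=5$, suppose that this restriction does not have projective image $\mathrm{PSL}_2(\mathbf F_5)$. Then $\rho$ comes, up to twist, from a Hilbert eigenform.*

For $n\ge3$ we do not prove that the $Z^*_\sigma$ are effective, and we do not compare different inertial types or different values of $*$.

### Previous results

The conjecture is due to Breuil and Mézard [BM]. For $\mathrm{GL}_2(\mathbf Q_p)$ it was proved by Kisin [K2], Paškūnas, Hu–Tan and Tung, using $p$-adic local Langlands. The main results for other groups restrict the weight:

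- $n=2$ and $\lambda=0$, by Gee–Kisin [GK] and Caraiani–Emerton–Gee–Savitt [CEGS];
- $n=3$ and $\lambda=0$, by Bartlett–Le Hung–Levin [BLL];
- crystalline weights of size at most about $p$, by Bartlett [B2] (see also [G]);
- generic tame types, with $K$ unramified and $p$ large relative to $\lambda$, by Le–Le Hung–Levin–Morra [LLLM] and Feng–Le Hung [FL].

In unbounded weight, [BGK] constrains the possible reductions. Emerton–Gee–Pan–Zhu [EGPZ] construct global lifts on prescribed components, without proving that they are modular. Jiang [J] proves a classicality theorem in parallel weight, and Matsumoto has used classicality to treat some cases with $K=\mathbf Q_{p^2}$.

### Method

Bartlett [B1, B2] compares crystalline Breuil–Kisin modules with degenerations of flag varieties. His weight bounds are needed to trivialize a connection integrally. We instead let the integral connection, that is, the prismatic stratification, vary in an affine space.

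Pairs consisting of a stratification and a stable lattice then give a local model in every weight (§3). Its top-dimensional cycles are detected by torus localization, a tool also used in [B2, FL]. Intersecting with the graph of Frobenius transfers cycle identities to Galois representations (§4).

We apply this to modules whose Frobenius has an extra pole. A pole along $\varphi(E)$ can be moved to $E$ by a partial Frobenius, as for Drinfeld's shtukas, and this gives Theorem A (§5). A pole along $u=0$ produces tame types, and this reduces Theorems B and C to weight two (§§6–7).

## 2. Crystals

### 2.1. Notation

Fix $*$. Let $\pi$ be a uniformizer of $K$, with minimal polynomial $E(u)$ over $W=W(k)$. Let $\mathfrak S=W[[u]]$, with $\varphi(u)=u^p$. Let $\mathfrak S^\bullet$ be the Čech nerve of $(\mathfrak S,E)$ in the absolute prismatic site of $\mathcal O_K$ if $*=\mathrm{cr}$, and in the log prismatic site if $*=\mathrm{ss}$. Write $p_1,p_2:\mathfrak S\to\mathfrak S^1$, $u=p_1(u)$ and $v=p_2(u)$. Put
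$$X=\frac{v-u}{E(u)},\ \ a=E'(\pi)\quad(\mathrm{cr});\qquad z=\frac vu,\ \ X=\frac{z-1}{E(u)},\ \ a=\pi E'(\pi)\quad(\mathrm{ss}).$$

The $p_i$ are completely flat, and $X$ topologically generates $\mathfrak S^1$ as a $\delta$-ring over $\mathfrak S$. The ring $\mathfrak S^1/E$ is the completed divided power polynomial ring $\mathcal O_K\{X\}$, with group law $X\oplus X'=X+X'+aXX'$ [GMW, §2]. In particular $\mathfrak S^1$ is topologically free over $\mathfrak S$. Fix a continuous $p_1$-linear map $\partial:\mathfrak S^1\to\mathfrak S$ that kills $1$ and lifts "coefficient of $X$".

For an $\mathcal O$-algebra $A$ topologically of finite type, a subscript $A$ denotes completed tensor product over $\mathbf Z_p$. Index the embeddings $\iota_j:W\to\mathcal O$ by $j\in\mathbf Z/f$, so that $\iota_{j+1}\varphi=\iota_j$. Then $\mathfrak S_A=\prod_jA[[u]]$, and $\varphi$ maps factor $j$ to factor $j+1$. Define $j(\kappa)$ by $\kappa|_W=\iota_{j(\kappa)}$. Let $E_\kappa$ be $u-\kappa(\pi)$ in factor $j(\kappa)$ and $1$ in the other factors.

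A *crystal* is a finite $\mathfrak S_A$-module $M$ with a stratification $p_2^*M\cong p_1^*M$. On a free module with a basis, this is a cocycle in $\mathrm{GL}_n(\mathfrak S^1_A)$. We write $Z^i(M)$ and $H^i(M)$ for the cocycles and cohomology of $M\widehat\otimes\,\mathfrak S^\bullet$.

An ideal is *invariant* if its images under $p_1$ and $p_2$ generate the same ideal. Examples are $(E_\kappa)$, $(\varphi(E_\kappa))$, $(\varpi^{l+1},\varpi^lu^b)$, and also $(u)$ when $*=\mathrm{ss}$.

For $i\ge1$, the element $\varphi^i(X)$ vanishes in the $p$-torsion-free ring $\mathfrak S^1/E$: its numerator is divisible by $E$, and $\varphi^i(E)$ is nonzero in $\mathcal O_K$. So $\varphi$ kills the augmentation ideal modulo $E$. Hence every cocycle $\eta$ satisfies
$$\varphi(\eta)\equiv1\pmod E.\tag{2.1}$$

### 2.2. Results used

**(F1)** Finite étale $\varphi$-modules over $\mathfrak S[1/u]^\wedge_p$ with a compatible stratification are equivalent to finitely generated $\mathbf Z_p$-representations of $G_K$ ([BS, §3], [KY, §7], [DL]). We write $\rho\mapsto D(\rho)$ for the covariant equivalence.

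**(F2)** An *$F$-crystal* is an $\mathfrak S$-free crystal $M$ with an isomorphism of crystals $\varphi^*M[1/E]\cong M[1/E]$. Under (F1), $F$-crystals are equivalent to lattices in crystalline, respectively semistable, representations [BS, DL]. The $\kappa$-labelled weights are the elementary divisors at $E_\kappa$ of $M$ relative to $\varphi^*M$.

**(F3)** The ring $R^{\mu,\tau,*}[1/p]$ represents the corresponding condition on finite $\Lambda$-algebras. It is generically smooth, and equidimensional of dimension $n^2+\dim\mathrm{Fl}_\mu$, where $\mathrm{Fl}_\mu$ is the variety of filtrations of type $\mu$. It is formally smooth over the moduli of $(\varphi,N)$-modules with descent data [K1, §§2.7, 3.3]. Here $\mu$ may be irregular.

**(F4)** Let $\mathcal X$ be the Emerton–Gee stack of rank $n$ étale $(\varphi,\Gamma)$-modules, equivalently $(\varphi,G_K)$-modules. Then $\mathcal X_{\rm red}$ is algebraic of dimension $\delta$, and its pullback to $\operatorname{Spf}R$ is defined by a quotient $R^{\rm alg}$ of dimension $n^2+\delta$ [EG, §§2.7, 3.6, 6.5].

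### 2.3. Coordinates on stratifications

**Lemma 2.1.**

(a) *If a crystal $V$ is killed by $E$, then $\partial:Z^1(V)\to V$ is bijective and $H^2(V)=0$.*

(b) *For each $y\in M_n(\mathfrak S_A)$ there is a unique cocycle $\varepsilon_y\equiv1\bmod E$ with $\partial\varepsilon_y=Ey$. Modulo any invariant ideal, $\varepsilon_y\equiv\varepsilon_{y'}$ if and only if $Ey\equiv Ey'$.*

(c) *Let $\mathfrak p\subset EM_n(\mathfrak S_A)$ be closed under multiplication and defined by requiring each entry to lie in a given invariant ideal. Then $\varepsilon_y\in1+\mathfrak p\mathfrak S^1_A$ if and only if $Ey\in\mathfrak p$.*

*Proof.* (a) Let $\eta(X)$ be the stratification. Differentiating $g(X\oplus X')=g(X)+\eta(X)g(X')$ at $X'=0$ gives
$$(1+aX)g'(X)=\eta(X)g'(0),\qquad g(0)=0.$$
With divided powers, this equation has a unique solution for each value of $g'(0)$. The solution is a cocycle, since the defect in the cocycle identity has zero $X'$-derivative and vanishes at $X'=0$.

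The invariant derivation $(1+aX)\,d/dX$ of $\mathcal O_K\{X\}$ is split surjective with kernel $\mathcal O_K$. Tensoring with $V$ gives a two-term resolution by coinduced comodules, so $H^2(V)=0$.

(b), (c) Filter $\mathfrak p$ by the $\mathfrak p\cap E^iM_n$. This gives a central filtration of $1+\mathfrak p$ whose graded pieces are killed by $E$. By (a), a cocycle lifts through each step, and $\partial$ identifies its lifts with the lifts of its image under $\partial$. So $\partial$ is a bijection from cocycles in $1+\mathfrak p\mathfrak S_A^1$ onto $\mathfrak p$. Apply this to $\mathfrak p$, to $EM_n$, and to the image of $EM_n$ modulo an invariant ideal. ∎

### 2.4. Stable lattices in characteristic zero

In this subsection $p$ is inverted. Let $V_\kappa(i)$ be the rank one crystal $(E_\kappa^i)/(E_\kappa^{i+1})$. Its cocycle is $(1+\kappa(a)X)^i$.

**Lemma 2.2.** *Let $N$ be a free crystal with cocycle $\equiv1\bmod E$. The $E_\kappa$-adic completion of $N[1/p]$ has a unique basis, congruent to the given one modulo $E_\kappa$, in which the cocycle is $1$. In this basis the stable lattices are exactly those graded by powers of $E_\kappa$.*

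*Thus the stable lattices form a disjoint union of flag varieties, one for each relative position $\mu_\kappa$. For such a lattice $L$, locally on the base, $L/E_\kappa L\cong\bigoplus_iV_\kappa(\mu_{\kappa,i})$.*

*Proof.* The coboundary $V_\kappa(i)\to Z^1(V_\kappa(i))\cong V_\kappa(i)$ is multiplication by $i\kappa(a)$, which is invertible for $i\ge1$. Successive approximation gives the basis.

Write $p_2(E_\kappa)=E_\kappa\zeta$. The stratification sends $\sum l_iE_\kappa^i$ to $\sum l_iE_\kappa^i\zeta^i$. The $\zeta^i$ are linearly independent modulo $E_\kappa$, so any finitely many of them admit dual linear functionals. A lattice is therefore stable exactly when it contains the homogeneous parts of its elements. ∎

**Lemma 2.3.** *Work over a finite extension $\Lambda'$ of $\Lambda$.*

(a) *The crystals $\varphi^*V_\kappa(i)$, $i\in\mathbf Z$, are simple and pairwise non-isomorphic. If $*=\mathrm{ss}$, the same holds for the $(u^i)/(u^{i+1})$ in each factor $j$.*

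(b) *Let $g$ be $\varphi(E_\kappa)$, or $u$ in one factor if $*=\mathrm{ss}$. Let $V=\bigoplus V_i$ be a sum of crystals that are free of rank one modulo $g^l$. Suppose that $V$ has no repeated Jordan–Hölder factor. Then every deformation of $V$ over a finite local $\Lambda'$-algebra $A$, free modulo $g^l$, splits compatibly as $\bigoplus V_{i,A}$. Its subcrystals with $A$-flat quotient are exactly the $\bigoplus g^{b_i}V_{i,A}$.*

*Proof.* (a) Base change to $A_{\inf}/\varphi(E)[1/p]\cong\mathbf C_p$ is exact and faithful, because $\varphi(E)$ is irreducible over $W[1/p]$. It takes $\varphi^*V_\kappa(i)$ to the semilinear $G_K$-module $\mathbf C_p(i)\otimes_{K,\kappa}\Lambda'$. This is simple over $\mathbf C_p\otimes_K\Lambda'$, since $G_K$ permutes the factors of that ring transitively. Tate's theorem distinguishes the values of $i$. For the second assertion, the cocycles $z^i$ are distinct modulo $u$.

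(b) For $i\ne i'$ put $U=V_i^\vee\otimes V_{i'}$. Then $H^0(U)=0$, so $U$ injects into $Z^1(U)$. Applying Lemma 2.1(a) to the $E$-adic filtration of an integral model shows that $\partial:Z^1(U)\to U$ is injective. Counting dimensions gives $H^1(U)=0$. The splitting therefore lifts, by induction on the length of $A$.

The subcrystals of $V$ are the $\bigoplus g^{b_i}V_i$. A flat lift of one of them is the largest subobject of $V_A$ with the given set of Jordan–Hölder factors, so it is unique. ∎

## 3. The local model

Chow groups have rational coefficients. Let $G=\mathrm{GL}_n^f$ over $\mathcal O$, with diagonal torus $T$. The *flat part* of a scheme or formal scheme over $\mathcal O$ is obtained by killing $\varpi$-power torsion.

**Lemma 3.1.** *Let $H$ be $G$ or $T$. Let $Y$ be a flat $p$-adic formal $\mathcal O$-scheme of finite type with an $H$-action, whose special fibre is equivariantly quasi-projective of pure dimension $l$. Let $s$ be an equivariant map from $Y$ to a representation of rank $c$.*

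*Suppose that the generic fibre of $Z=s^{-1}(0)$ has dimension at most $l-c$ and is generically reduced. If $Z'$ is the flat part of $Z$, then $s^![Y_{\mathbf F}]=[Z'_{\mathbf F}]$ in $A^H_*(Z_{\mathbf F})$.*

*Proof.* Let $\mathcal H_i$ be the Koszul homology sheaves of $s$, and let $\mathcal H_i'$ be their quotients by $\varpi$-power torsion. A coherent torsion sheaf $\mathcal T$ satisfies $[\mathcal T/\varpi]=[\mathcal T[\varpi]]$. So the Koszul complex on $Y_{\mathbf F}$ has class $\sum(-1)^i[\mathcal H_i'/\varpi]$ in equivariant $G$-theory.

At a generic point of $Z[1/p]$, the $c$ components of $s$ generate the maximal ideal of a local ring of dimension $c$, so they form a regular sequence. Hence $\mathcal H'_i/\varpi$ has dimension less than $l-c$ for $i>0$. Also $\mathcal H_0'=\mathcal O_{Z'}$. Apply Riemann–Roch ([Fu, §18.3], [EdG]) and take the terms of dimension $l-c$. ∎

### 3.1. The space of stable lattices

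Put $d=E\varphi(E)$ if $*=\mathrm{cr}$ and $d=uE\varphi(E)$ if $*=\mathrm{ss}$. Fix a large integer $h$, and put $m=4h+1$.

Let $\mathrm{Gr}$ be the projective $\mathcal O$-scheme of lattices $d^hL_0\subset L\subset d^{-h}L_0$, where $L_0=\mathfrak S_A^n$. Let $B$ be the affine space $M_n(\mathfrak S_{\mathcal O}/d^m)$. We represent its points by polynomials of degree less than $\deg d^m$. Define
$$\mathcal C=\{(y,L):L\text{ is stable under }\varepsilon_y\}\subset\widehat B\times\widehat{\mathrm{Gr}}.$$

If $L=PL_0$, stability means that $p_1(P)^{-1}\varepsilon_y\,p_2(P)$ is integral. This is a closed condition, and it depends only on $y\bmod d^{2h}$. By Grothendieck's existence theorem we may also regard $\mathcal C$ as a projective scheme over the ring of functions on $\widehat B$.

The *gauge group* $\mathrm{GL}_n(\mathfrak S_A/Ed^m)$ acts on $\widehat B$ and on $\mathcal C$ by change of basis. Its subgroup $G$ acts on $B$ by conjugation.

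For dominant $\nu\in(\mathbf Z^n)^f$, let $\mathrm{Gr}_\nu\subset\mathrm{Gr}_{\mathbf F}$ be the orbit of $u^\nu L_0$. Let $\mathcal C_\nu\subset\mathcal C_{\mathbf F}$ be its preimage.

**Lemma 3.2.** *The fibre $B_\nu$ of $\mathcal C_\nu$ over $u^\nu L_0$ is a linear subspace of $B_{\mathbf F}$, and the weights of $T$ on $B_{\mathbf F}/B_\nu$ are roots. The stratum $\mathcal C_\nu$ is irreducible of dimension at most $\dim B_{\mathbf F}+\delta$.*

*Proof.* Modulo $\varpi$, we have $E=u^e$ and $v$ is a unit multiple of $u$. So stability says that the $(i,i')$ entry of $\varepsilon_y-1$ in factor $j$ is divisible by $u^{\max(e,\,\nu_{j,i}-\nu_{j,i'})}$. By Lemma 2.1(c), this is equivalent to the same condition on $Ey$. This proves the first assertion.

The gauge group is connected and acts transitively on $\mathrm{Gr}_\nu$, which has dimension $\sum_{j,\,i<i'}(\nu_{j,i}-\nu_{j,i'})$. Thus $\mathcal C_\nu$ is irreducible, and
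$$\dim\mathcal C_\nu=\dim B_{\mathbf F}+\sum_{j,\ i<i'}\min(e,\nu_{j,i}-\nu_{j,i'})\le\dim B_{\mathbf F}+\delta.\qquad∎$$

### 3.2. Types and their characters

In characteristic zero, a lattice has a relative position at each zero of $d$. Let $\mu=(\mu_\kappa)$ be strictly dominant. We use three kinds of *type* $t$, with trivial position at all zeros not mentioned.

- $t=(\mu)$: position $\mu_\kappa$ at each $E_\kappa$.
- $t=(\mu;\kappa,i)$: in addition, position $(1^i,0^{n-i})$ at each of the $p$ zeros of $\varphi(E_\kappa)$, for one $\kappa$.
- $t=(\mu;\nu)$, when $*=\mathrm{ss}$: the positions of $(\mu)$, and position $\nu_j$ at $u=0$ in each factor $j$.

Only finitely many types occur in any argument, and we choose $h$ large enough for all of them.

Let $Y_t\subset\mathcal C$ be the reduced closure of the open part of the type $t$ locus of $\mathcal C[1/p]$ on which that locus is smooth of relative dimension $\delta$ over $\widehat B[1/p]$. It is flat over $\mathcal O$ and gauge-invariant. Its special fibre has pure dimension $\dim B_{\mathbf F}+\delta$.

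Introduce variables $x_j=(x_{j,1},\dots,x_{j,n})$. Let $\mathsf e_i$ be the elementary symmetric polynomials, and let $o_\nu$ be the sum of the monomials in the $S_n^f$-orbit of $x^\nu$. Define
$$\mathrm{ch}(\mu)=\prod_\kappa\sum_{w\in S_n}\mathrm{sgn}(w)\,x_{j(\kappa)}^{w\mu_\kappa},$$
$$\mathrm{ch}(\mu;\kappa,i)=\mathrm{ch}(\mu)\,\mathsf e_i(x_{j(\kappa)+1}^p),\qquad \mathrm{ch}(\mu;\nu)=\mathrm{ch}(\mu)\,o_\nu .$$

**Proposition 3.3.** *If $\sum c_t\,\mathrm{ch}(t)=0$, then $\sum c_t[Y_{t,\mathbf F}]=0$ as a cycle.*

*Proof.* **Step 1: one fibre.** Let $y^0\in B(\mathcal O)$ be the diagonal point given by the crystal $\varphi^*\big(\bigoplus_{i=1}^n(uE)^{2hi}\mathfrak S_{\mathcal O}\big)$, with $u$ omitted if $*=\mathrm{cr}$. Lemma 2.3(b) applies to $L_0/\varphi(E_\kappa)L_0$, and to $u^{-h}L_0/u^hL_0$ if $*=\mathrm{ss}$.

Together with Lemma 2.2, this shows that $Y_t[1/p]$ is smooth over $\widehat B[1/p]$ along its fibre over $y^0$. It also shows that this fibre is a disjoint union of copies of $\mathrm{Fl}_\mu$, one for each diagonal modification of the prescribed type away from $E$.

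The $T$-fixed points of the fibre are the diagonal lattices of type $t$. At a fixed point with exponents $(w_\kappa\mu_\kappa)$ along $E$, the product of the tangent weights is $\prod_\kappa\mathrm{sgn}(w_\kappa)\cdot\mathfrak e$. Here $\mathfrak e$ is a product of roots independent of $t$.

**Step 2: localization.** Modulo $\varpi$, the element $E_\kappa$ becomes $u$ in factor $j(\kappa)$, and $\varphi(E_\kappa)$ becomes $u^p$ in factor $j(\kappa)+1$. Invert the nonzero elements of $A_T^*(\mathrm{pt})$, and write $x^\nu$ for the class of the point $u^\nu L_0$. Lemma 3.1, the localization formula [EdG] and specialization give
$$(y-y^0)^![Y_{t,\mathbf F}]=\mathrm{ch}(t)/\mathfrak e\quad\text{in }A_*^T(\mathrm{Gr}_{\mathbf F})_{\rm loc}.$$
By homotopy invariance, $\xi=\sum c_t[Y_{t,\mathbf F}]$ has class zero in $A^T_*(B_{\mathbf F}\times\mathrm{Gr}_{\mathbf F})_{\rm loc}$.

**Step 3: from classes to cycles.** By Lemma 3.2, $\xi=\sum n_\nu[\overline{\mathcal C_\nu}]$. Suppose $\xi\ne0$. Let $\Omega$ be the union of the $\overline{\mathrm{Gr}_\nu}$ with $n_\nu\neq0$. By the localization theorem, $\xi$ already vanishes in $A_*^T(B_{\mathbf F}\times\Omega)_{\rm loc}$.

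Choose $\nu$ maximal with $n_\nu\neq0$. Restrict to the open set $B_{\mathbf F}\times\mathrm{Gr}_\nu$, and then to $B_{\mathbf F}\times\{u^\nu L_0\}$. We obtain $n_\nu[B_\nu]=0$. But $[B_\nu]$ is a product of roots, hence nonzero. This is a contradiction. ∎

## 4. Intersecting with Frobenius

### 4.1. A finite-dimensional presentation

Let $\mathcal Y$ be the stack of rank $n$ projective $\mathfrak S_A$-modules $M$ with an identification $\varphi^*M[1/d]=M[1/d]$ such that
$$d^h\varphi^*M\subset M\subset d^{-h}\varphi^*M .$$
It is a $p$-adic formal algebraic stack of finite type ([PR, §2], [EG′, §5]). Let $\mathcal S\to\mathcal Y$ classify stratifications on $M$ compatible with this identification.

A basis of $M$ identifies $\varphi^*M$ with $L_0$, and is itself given by the columns of a matrix $P$ with $PL_0\in\mathrm{Gr}$. A change of basis replaces $P$ by $\varphi(g)^{-1}Pg$.

Let $Q$ be the formal scheme of such $P$ for which $d^hP$ is a polynomial of degree less than $\deg d^{m+2h}$. Equivalently, $Q$ classifies lattices $L$ with $n$ elements of $L/d^{m+h}L_0$ that generate $L$. So $Q\to\widehat{\mathrm{Gr}}$ is smooth. Let $\gamma$ be its locally constant relative dimension. The group $G$ acts on $Q$ by change of basis.

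**Lemma 4.1.** *The map $Q\to\mathcal Y$ is smooth and surjective, of relative dimension $\gamma$. The map $[Q_{\mathbf F}/G]\to\mathcal Y_{\mathbf F}$ is a composite of affine-space bundles.*

*Proof.* We use the argument of [PR, §2]. Let $\mathfrak b\subset A$ be an ideal killed by $\varpi$, and let $P'\in P(1+d^m\mathfrak bM_n)$. Since $pm-2h>m$, the map $g\mapsto P^{-1}\varphi(g)P'$ is a $u$-adic contraction of $1+d^m\mathfrak bM_n$. So exactly one $g$ in this group satisfies $P'=\varphi(g)^{-1}Pg$. Taking $P'$ to be the polynomial truncation of $P$ proves formal smoothness.

Now take $\mathfrak b=A$ to be an $\mathbf F$-algebra. We obtain $\mathcal Y_{\mathbf F}=[\widetilde{\mathrm{Gr}}/H]$. Here $H=\mathrm{GL}_n(\mathfrak S_{\mathbf F}/d^m)$ acts by $\varphi$-conjugation on the space $\widetilde{\mathrm{Gr}}$ of lattices $L$ with a basis of $L/d^mL$. Both maps $\widetilde{\mathrm{Gr}}\to\mathrm{Gr}_{\mathbf F}$ and $\widetilde{\mathrm{Gr}}\to\mathcal Y_{\mathbf F}$ are $H$-torsors. The map $Q_{\mathbf F}\to\widetilde{\mathrm{Gr}}$ is an affine-space bundle, and $H$ is the semidirect product of $G$ with a successive extension of vector groups. The remaining assertions follow. ∎

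Put $S=\mathcal S\times_{\mathcal Y}Q$.

**Lemma 4.2.** *There is a $G$-equivariant map $s:\mathcal C\times_{\widehat{\mathrm{Gr}}}Q\to\widehat B$ whose zero locus is $S$.*

*Proof.* For $(y_0,P)$ in the source and $y_1\in M_n(\mathfrak S_A)$, put $y=y_0+d^my_1$. The cocycle $\eta_y=p_1(P)^{-1}\varepsilon_y\,p_2(P)$ is integral. By (2.1) and Lemma 2.1, $\varphi(\eta_y)=\varepsilon_{\Phi(y)}$ for a unique $\Phi(y)$. Compatible stratifications on $M$ correspond exactly to solutions of $\Phi(y)=y$.

Write $\Phi=\Phi_0+d^m\Phi_1$ by Weierstrass division. We claim that $\Phi_1(y)=y_1$ has a unique solution $y_1$ whenever $\varpi$ is nilpotent in $A$.

Put $\mathfrak a_{l,b}=(\varpi^{l+1},\varpi^lu^b)$ and $c=\deg d$. Suppose $y_1\equiv y_1'\bmod\mathfrak a_{l,b}$. By Lemma 2.1(b),
$$\eta_y\equiv\eta_{y'}\pmod{\mathfrak a_{l,\,b+c(m-2h)}}.$$
Apply $\varphi$, then $\partial$, and take the quotient on division by $Ed^m$. This gives
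$$\Phi_1(y)\equiv\Phi_1(y')\pmod{\mathfrak a_{l,\ pb+pc(m-2h)-cm-e}},$$
and this ideal is contained in $\mathfrak a_{l,b+1}$. Iteration and induction on $l$ prove the claim.

The solution is functorial in $A$, and is $G$-equivariant by uniqueness. Set $s(y_0,P)=\Phi_0(y)-y_0$. ∎

In particular $\mathcal S$ is a $p$-adic formal algebraic stack, affine and of finite type over $\mathcal Y$. By gauge invariance, the condition $(\varphi^*M,M)\in Y_t$ defines a closed substack of $\mathcal S$. Let $\mathcal S_t$ be its flat part, and let $S_t\subset S$ be the preimage of $\mathcal S_t$.

### 4.2. Passage to Galois representations

Consider the lattices $M\subset D(\rho^{\rm univ})$ that satisfy the bound defining $\mathcal Y$ and are preserved by the stratification. The second condition is closed. Kisin's construction [K1, §1] therefore represents this functor by the formal completion $\widehat{\mathcal K}$ of a projective $R$-scheme $\Theta:\mathcal K\to\operatorname{Spec}R$.

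By (F1), an Artinian point of $\widehat{\mathcal K}$ is a point of $\mathcal S$ together with a basis of its Galois representation lifting the given residual basis. Hence, at corresponding closed points and after extending residue fields,
$$\widehat{\mathcal O}_{\mathcal K}[[\gamma\text{ variables}]]\cong\widehat{\mathcal O}_S[[n^2\text{ variables}]].\tag{4.1}$$

Let $\mathcal K_t\subset\mathcal K$ be the closed subscheme obtained from $\mathcal S_t$. It is $\mathcal O$-flat. Call $t$ *admissible* if, for every $\bar r$, the scheme $\mathcal K_t[1/p]$ has dimension at most $n^2+\delta$ and is reduced at the generic points of its components of that dimension. In this case put
$$Z(t)=\Theta_*[\mathcal K_{t,\mathbf F}]_{n^2+\delta}.$$
By the projection formula, $Z(t)$ is the specialization of the $(n^2+\delta)$-dimensional cycle $\Theta_*[\mathcal K_t[1/p]]$.

**Theorem 4.3.** *If the types $t$ are admissible and $\sum c_t\,\mathrm{ch}(t)=0$, then $\sum c_tZ(t)=0$.*

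*Proof.* By (4.1) and admissibility, Lemma 3.1 applies to $s$ on $Y_t\times_{\widehat{\mathrm{Gr}}}Q$. Pull the identity of Proposition 3.3 back along $Q\to\widehat{\mathrm{Gr}}$ and apply $s^!$. This gives $\sum c_t[S_{t,\mathbf F}]=0$ in $A^G_*(S_{\mathbf F})$. Lemma 4.1 and homotopy invariance then give
$$\sum c_t[\mathcal S_{t,\mathbf F}]=0\quad\text{in }A_\delta(\mathcal S_{\mathbf F}).$$

The stack $\mathcal S_{\mathbf F}$ is the quotient of a separated finite type scheme by $H$. By Grothendieck's existence theorem, $\widehat{\mathcal K}_{\mathbf F}\to\mathcal S_{\mathbf F}$ algebraizes to a map $\mathcal K_{\mathbf F}\to\mathcal S_{\mathbf F}$. By (4.1), this map is flat and raises the dimensions of cycles by $n^2$. Flat pullback gives
$$\sum c_t[\mathcal K_{t,\mathbf F}]=0\quad\text{in }A_{n^2+\delta}(\mathcal K_{\mathbf F}).$$

Evaluating a crystal on $A_{\inf}$ and inverting $u$ gives an étale $(\varphi,G_K)$-module. This defines a map $\mathcal S_{\mathbf F}\to\mathcal X$ compatible with (F1). It sends the reduced substack into $\mathcal X_{\rm red}$. Consequently $\Theta$ maps $(\mathcal K_{\mathbf F})_{\rm red}$ into $\operatorname{Spec}R^{\rm alg}$.

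So $\sum c_tZ(t)$ is rationally equivalent to zero on $\operatorname{Spec}R^{\rm alg}$. By (F4) it is a cycle of top dimension there, and therefore it is zero. ∎

## 5. Proof of Theorem A

We compute with points of $\mathcal K[1/p]$ in finite local $\Lambda$-algebras $A$. Each comes from a pair $(\rho,M)$ over an $\mathcal O$-order in $A$. It is determined by $\rho[1/p]$ and $M[1/p]$, since $M=M[1/p]\cap D(\rho)$.

We repeatedly use the following modification. Let $g$ be $E_\kappa$, or $u$ in one factor if $*=\mathrm{ss}$. Then the preimage in $M$ of a subcrystal of $(M/gM)[1/p]$ is again an $\mathfrak S$-free crystal. Indeed, the quotient is finite and torsion-free over $W$, so has projective dimension at most one over $\mathfrak S$.

**Proposition 5.1.** *The type $(\mu)$ is admissible, and $Z((\mu))=Z^*(\mu-\mu_0)$.*

*Proof.* By Lemma 2.2, $Y_{(\mu)}[1/p]$ is the entire locus of type $(\mu)$. So the points of $\mathcal K_{(\mu)}[1/p]$ are $F$-crystals of weights $\mu$. By (F2) and (F3), $\Theta$ is a proper surjective monomorphism from this scheme to the generically smooth scheme $\operatorname{Spec}R^{\mu,*}[1/p]$. ∎

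**Proposition 5.2.** *The type $t=(\mu;\kappa,i)$ is admissible, and*
$$Z(t)=\sum_\omega Z^*(\mu+\omega-\mu_0).$$
*Here $\omega$ runs over the permutations of $(1^i,0^{n-i})$, placed at $\kappa$, for which $\mu+\omega$ is strictly dominant.*

*Proof.* Let $(\rho,M)$ be an $A$-point of $\mathcal K_t[1/p]$. It has type $t$: the condition at $E$ is closed by Lemma 2.2, and the other conditions are closed because they are minuscule.

By Lemma 2.2, $(M/E_\kappa M)[1/p]=\bigoplus_lV_\kappa(\mu_{\kappa,l})\otimes A$. The $\mu_{\kappa,l}$ are distinct. By Lemma 2.3, the subcrystal of $(\varphi^*M/\varphi(E_\kappa))[1/p]$ defined by $M$ is therefore the Frobenius pullback of
$$\bigoplus_{\omega_l=0}V_\kappa(\mu_{\kappa,l})\otimes A$$
for a unique permutation $\omega$ of $(1^i,0^{n-i})$. Let $M'\subset M$ be the preimage of this sum.

Along $\varphi(E)$ we have $\varphi^*M'=M=M'$. Along $E$ we have $\varphi^*M'=\varphi^*M$, and $M'$ has position $\mu+\omega$, which is dominant. So $M'$ is an $F$-crystal. By (F2), $\rho$ is a point of $R^{\mu+\omega,*}[1/p]$ and determines $M'$.

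Thus $\mathcal K_t[1/p]$ is a disjoint union of schemes $\mathcal K_\omega$ lying over $\operatorname{Spec}R^{\mu+\omega,*}[1/p]$. We recover $M$ from $M'$ and the full flag attached to $M$ at $E_\kappa$ by Lemma 2.2. That flag refines the flag attached to $M'$. So the fibres of $\mathcal K_\omega$ have tangent spaces of dimension at most $\delta-\dim\mathrm{Fl}_{\mu+\omega}$. Together with (F3), this proves admissibility.

If $\mu+\omega$ is irregular, the image of $\mathcal K_\omega$ has dimension less than $n^2+\delta$, and it contributes zero.

If $\mu+\omega$ is regular, the map from $\mathcal K_\omega$ is a monomorphism. To see that it is surjective, start with an $F$-crystal $M'$ of these weights over the integers of a finite extension of $\Lambda$. Let $M\subset E_\kappa^{-1}M'$ be the preimage of the summands of $(E_\kappa^{-1}M'/M')[1/p]$ with $\omega_l=1$. Then $(\varphi^*M,M)$ has type $t$. By Lemmas 2.2 and 2.3(b), the type $t$ locus is smooth of relative dimension $\delta$ over $\widehat B[1/p]$ at this point. So the point lies in $Y_t$. ∎

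Let $\mathcal R$ be the ring of $S_n^f$-invariant Laurent polynomials in the $x_{j,i}$. It is the representation ring of $G_{\mathbf F}$. By Weyl's formula,
$$\mathrm{ch}(\lambda+\mu_0)=\mathrm{ch}(\mu_0)\,\chi_\lambda,\qquad \chi_\lambda=\prod_\kappa s_{\lambda_\kappa}(x_{j(\kappa)}),$$
where $s_{\lambda_\kappa}$ is the Schur function. The $\chi_\lambda$ span $\mathcal R$. By Theorem 4.3 and Proposition 5.1, the assignment $\chi_\lambda\mapsto Z^*(\lambda)$ extends to an additive map $Z^*$ on $\mathcal R$. Moreover, for every admissible $t$,
$$Z(t)=Z^*\big(\mathrm{ch}(t)/\mathrm{ch}(\mu_0)\big).\tag{5.1}$$

Proposition 5.2 and Pieri's rule now give
$$Z^*\big(\chi_\lambda\,\mathsf e_i(x_{j+1}^p)\big)=Z^*\big(\chi_\lambda\,\mathsf e_i(x_j)\big)$$
for all $\lambda,i,j$. So $Z^*$ kills the ideal $I$ generated by the differences $\mathsf e_i(x_{j+1}^p)-\mathsf e_i(x_j)$.

It remains to check that restriction is an isomorphism from $\mathcal R/I$ to the Grothendieck group of $\mathbf F[\mathrm{GL}_n(k)]$-modules. Restriction kills $I$ because $\bar\iota_{j+1}^{\,p}=\bar\iota_j$.

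Modulo $I$, we have $g(x_{j+1}^p)\equiv g(x_j)$ for every symmetric $g$. By Steinberg's tensor product theorem, a simple character whose highest weight is not $p$-restricted is then congruent to a sum of simple characters of smaller height. Here height means pairing with the sum of the positive coroots. So the restricted simple characters span $\mathcal R/I$.

These characters restrict to the irreducible representations of $\mathrm{GL}_n(k)$. Two have the same restriction only if they differ by a product of powers of the $\mathsf e_n(x_{j+1}^p)/\mathsf e_n(x_j)$, and then they agree modulo $I$. This proves the isomorphism, and Theorem A. ∎

## 6. From weights to tame types

In this section $n=2$ and $*=\mathrm{ss}$.

Differentiating a stratification in $z$ at $z=1$ gives a logarithmic connection on the $u$-adic completion of $M[1/p]$. This is well defined: the $i$-th $\delta$-iterate of $X$ has derivative $1/\varphi^i(E)$, and these elements are $p$-adically bounded modulo each power of $u$. Call the eigenvalues of the residue the *exponents*. We use three facts.

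- Frobenius pullback multiplies exponents by $p$.
- The generalized eigenspaces of the residue are subcrystals of $(M/uM)[1/p]$. Indeed, the groupoid modulo $u$ is a commutative group, with law $z\mapsto z\otimes z$.
- A regular connection has exactly one logarithmic lattice with exponents in a prescribed set of representatives modulo $\mathbf Z$.

Let $\nu_j=(a_j+b_j,b_j)$, with $0\le a_j\le p-1$ and not all $a_j$ zero. For $w\in S_2$ and $\nu'$ in the $S_2^f$-orbit of $\nu$, the equations
$$\alpha_j=p\alpha_{j-1}+\nu_j'\quad(1\le j\le f),\qquad\alpha_f=w\alpha_0\tag{6.1}$$
have a unique solution, and $\alpha_j\in\frac1{q^2-1}\mathbf Z^2$.

Let $\tau(w,\nu')$ be the sum of the two characters by which inertia acts on $\pi^{-\alpha_{0,1}}$ and $\pi^{-\alpha_{0,2}}$, viewed in $\mathcal O^\times$ through an extension of $\iota_0$. This is the tame type attached to the character $\nu'$ of the torus $T_w(k)\subset\mathrm{GL}_2(k)$, which is split for $w=1$ and nonsplit otherwise.

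The differences $\Delta_j=\alpha_{j,1}-\alpha_{j,2}$ satisfy $\Delta_j=p\Delta_{j-1}\pm a_j$. Hence $|\Delta_j|\le1$. If one of them is an integer, then all are. Since the $a_j$ are not all zero, this forces all $a_j=p-1$, all $\Delta_j=\pm1$, and $w=1$. Call this the *exceptional case*. It is the only case in which $\tau(w,\nu')$ is scalar.

Let $Z_{w,\nu'}$ be the cycle of $R^{\mu_0,\tau(w,\nu'),\rm cr}/\varpi$. In the exceptional case, add to it the cycle of $R^{\mu_0,\tau(w,\nu'),\rm ss}/\varpi$.

**Proposition 6.1.** $\displaystyle Z^{\rm ss}(o_\nu)\le\frac12\sum_{w,\nu'}Z_{w,\nu'}.$

*Proof.* Put $t=(\mu_0;\nu)$. By (5.1), it suffices to show that $t$ is admissible and to bound $Z(t)$.

**Exponents.** On $Y_t[1/p]$, the exponents of $L$ in factor $j$ are those of $L_0$ plus a permutation of $\nu_j$. Indeed, this is a closed condition. It holds near the fibre over $y^0$ by Lemma 2.3(b), and every component of $Y_t[1/p]$ meets that fibre by properness.

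Take a closed point of $\mathcal K_t[1/p]$, and order the exponents of $M$ in factor $0$. Following this ordering through the factors gives a solution of (6.1). The two orderings give different pairs $(w,\nu')$, because $\Delta_0\neq0$. So $\mathcal K_t[1/p]$ is a disjoint union of pieces indexed by systems of exponents, and each system comes from at least two pairs $(w,\nu')$. We show that each piece satisfies the admissibility condition and contributes at most $Z_{w,\nu'}$.

**The Galois representation.** Let $(\rho,M)$ be an $A$-point of one piece. Let $K'$ be obtained by adjoining $\pi^{1/(q^2-1)}$ to the unramified quadratic extension of $K$. Pull $M$ back to the log prism $\mathfrak S'$ of $K'$, with variable $u'=u^{1/(q^2-1)}$. Its exponents become integers.

Successive modifications along generalized eigenspaces of the residue give a crystal $M'$ with all exponents zero and $M'[1/u']=M\otimes\mathfrak S'[1/u']$. By uniqueness of the lattice with exponents zero, $\varphi^*M'=M'$ at $u'=0$. So $M'$ is an $F$-crystal, and $\rho|_{G_{K'}}$ is semistable of weights $\mu_0$.

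The inertial descent datum on $(M'/u'M')[1/p]$ is the action on the monomials $u^{-\alpha_{j,i}}$. Hence $\rho$ has type $\tau(w,\nu')$. By (F2), $\rho$ determines $M'$, and therefore determines $M[1/u]$.

**The non-exceptional case.** The exponents of $M$ are distinct modulo $\mathbf Z$, so they determine its lattice at $u=0$. The piece therefore maps by a monomorphism to $\operatorname{Spec}R^{\mu_0,\tau(w,\nu'),\rm ss}[1/p]$. For a nonscalar type the monodromy vanishes. So (F3) gives both admissibility and the bound.

**The exceptional case.** After twisting by the rank one object with $P=u^{-b}$, we may assume that $b=0$. The exponents are then $\{0,-1\}$, and we may construct $M'$ over $K$ itself.

Let $D=(M'/uM')[1/p]$ be its $(\varphi,N)$-module. The $u$-adic completion of $M'[1/p]$ is $D[[u]]$, with constant connection matrix and constant Frobenius. In these terms
$$M=D[[u]]+u^{-1}\ell,\qquad\varphi^*M=D[[u]]+u^{-p}\varphi(\ell)[[u]]$$
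for an $N$-stable line $\ell\subset D$. On $Y_t[1/p]$ we have $L\subset L_0$ at $u=0$. This forces $\ell=\varphi(\ell)$.

Thus the fibre over $\rho$ embeds in the scheme of $(\varphi,N)$-stable lines in $D$, a closed subscheme of $\mathbf P^1$. If $\varphi^f$ has distinct eigenvalues, this scheme is reduced. It then has two points when $N=0$ and one point when $N\ne0$. It is finite unless $\varphi^f$ is scalar.

By (F3), repeated eigenvalues occur in codimension at least one, and scalar $\varphi^f$ in codimension at least two. This proves admissibility. It also shows that crystalline components are counted at most twice and the other components at most once, which is the stated bound. ∎

Let $\Pi_{w,\nu'}$ be the principal series ($w=1$) or cuspidal ($w\ne1$) representation of $\mathrm{GL}_2(k)$ attached to $\nu'$. It equals $\sigma^{\rm cr}(\tau(w,\nu'))$, except in the exceptional case, where it equals $\sigma^{\rm cr}(\tau(w,\nu'))\oplus\sigma^{\rm ss}(\tau(w,\nu'))$. We have an identity of Brauer characters
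$$\frac12\sum_{w,\nu'}\overline\Pi_{w,\nu'}=\overline{\mathrm{St}}\cdot o_\nu .\tag{6.2}$$
Indeed, both sides equal $q\,o_\nu$ on central elements, $o_\nu$ on regular split elements, and $-o_\nu$ on regular elliptic elements.

## 7. Proofs of Theorems B and C

Now let $n=2$ and $p>2$.

### 7.1. Patching

We use Taylor–Wiles–Kisin patching in two standard settings.

- **(Q)** Definite quaternion algebras over a totally real field, with Steinberg conditions at a finite set of places prime to $p$ ([K2, §2.2], [GK, §3 and Appendix B]).
- **(U)** Definite unitary groups of rank two, with minimal level away from $p$ [GK, §4].

Each gives an exact functor $M_\infty$ on representations of $\prod_{v\mid p}\mathrm{GL}_2(\mathcal O_{F_v})$. For local conditions $\mathcal D=(\lambda_v,\tau_v,*_v)_{v\mid p}$, put $\sigma_{\mathcal D}=\bigotimes_v\sigma^{*_v}(\tau_v)\otimes V_{\lambda_v}$. There is a constant $c>0$, independent of $\mathcal D$, with the following properties.

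**(P1)** $\mathrm{HS}(M_\infty(\overline\sigma_{\mathcal D}))\le c\prod_v\mathrm{HS}(R_v^{\lambda_v+\mu_0,\tau_v,*_v}/\varpi)$.

**(P2)** Equality holds if and only if the global deformation ring of type $\mathcal D$ is finite over $\mathcal O$ and all its characteristic zero points are automorphic.

**(P3)** $\mathrm{HS}(M_\infty(\bigotimes_vW_v))=c\prod_v\beta_{\bar\rho_v}(W_v)$ for $\mathbf F$-representations $W_v$ of $\mathrm{GL}_2(k_v)$.

Properties (P1) and (P2) are Kisin's multiplicity criterion ([K2, §2.2], [GK, §4.3]). They express that patched modules are maximal Cohen–Macaulay, with generic rank zero or a fixed constant on each component. The argument is the same for both values of $*$, since $\sigma^*(\tau)$ occurs with multiplicity one in the relevant generic representations.

Property (P3) is the argument of [GK]. Equality holds in (P1) for potentially Barsotti–Tate conditions, and the reductions of those types span the Grothendieck group rationally.

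In (Q) one fixes a determinant and a central character. Since $p$ is odd, congruent determinants differ by a twist, and fixing the determinant does not change local multiplicities. Finally, every $\bar r$ has a globalization in either setting in which all places above $p$ give $(K,\bar r)$, up to unramified twist [GK, Appendix A].

In (Q), finiteness and modularity are known for all conditions with $\lambda=0$, including semistable ones ([Sn], [BD, Théorème 3.2.2]; see also [EGPZ, §4]). Applying (P2) and (P3) to a globalization gives, for tame $\tau$ and both values of $*$,
$$\mathrm{HS}(R^{\mu_0,\tau,*}/\varpi)=\beta_{\bar r}(\overline{\sigma^*(\tau)}).\tag{7.1}$$
Compare [EG, §8.6].

### 7.2. Conclusion

**Proposition 7.1.** *For every $K$, $\bar r$ and dominant $\lambda$,*
$$\mathrm{HS}(R^{\lambda+\mu_0,\rm ss}/\varpi)\le\beta_{\bar r}(\overline{\mathrm{St}\otimes V_\lambda}).$$

*Proof.* Proposition 6.1, (6.2) and (7.1) give
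$$\mathrm{HS}(Z^{\rm ss}(o_\nu))\le\beta_{\bar r}(\overline{\mathrm{St}}\cdot o_\nu)$$
when $0\le a_j\le p-1$ and the $a_j$ are not all zero. If they are all zero, the same inequality is (7.1) after twisting by a character.

The character of every irreducible $\mathbf F$-representation $\sigma$ of $\mathrm{GL}_2(k)$ is a sum of such $o_\nu$. Hence $\mathrm{HS}(Z^{\rm ss}_\sigma)\le\beta_{\bar r}(\overline{\mathrm{St}}\otimes\sigma)$. Now apply Theorem A. ∎

By (P3), Proposition 7.1 is the reverse of the inequality (P1). We conclude:

**(★)** *In either setting, the equivalent conditions of* (P2) *hold whenever every $\tau_v$ is trivial and every $*_v=\mathrm{ss}$, for arbitrary weights.*

**Proof of Theorem C.** A de Rham representation is potentially semistable. Make a solvable totally real base change, preserving the hypotheses on $\bar\rho$, after which $\rho$ is semistable above $p$ and unipotently ramified elsewhere. The usual further base change and level raising and lowering [K2, §2.2] put $\rho$ in setting (Q). By (★), the restricted representation is modular. Solvable descent finishes the proof. ∎

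**Proof of Theorem B.** Globalize $\bar r$ in setting (U), which imposes no parity condition on the weights. Impose the given $(\lambda,\tau,*)$ at each of the $g$ places above $p$.

Choose a solvable totally real base change over which $\tau$ becomes trivial. Take it linearly disjoint from the field cut out by $\bar\rho$ and $\zeta_p$. By (★), the semistable deformation ring over the larger field is finite over $\mathcal O$, and its characteristic zero points are automorphic.

The original deformation ring is finite over that ring [BLGGT, Lemma 1.2.3]. Its characteristic zero points are automorphic by solvable descent. So (P2) and (P3) give
$$\mathrm{HS}(R^{\lambda+\mu_0,\tau,*}/\varpi)^g=\beta_{\bar r}\big(\overline{\sigma^*(\tau)\otimes V_\lambda}\big)^g .$$
Both numbers being raised to the $g$-th power are nonnegative, so they are equal. ∎

## References

- [B1] R. Bartlett, *Irreducibility of some crystalline loci with irregular Hodge–Tate weights*, arXiv, 2023.
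- [B2] R. Bartlett, *Degenerating products of flag varieties and applications to the Breuil–Mézard conjecture*, Selecta Math. (2024); *Cycle relations in the affine Grassmannian and applications to Breuil–Mézard for $G$-crystalline representations*, arXiv, 2023.
- [BD] C. Breuil, F. Diamond, *Formes modulaires de Hilbert modulo $p$ et valeurs d'extensions entre caractères galoisiens*, Ann. Sci. ÉNS (2014).
- [BGK] B. Bhatt, T. Gee, M. Kisin, *Reduction modulo $p$ of crystalline Galois representations via $\mu_p$-equivariance*, arXiv:2607.08660.
- [BLGGT] T. Barnet-Lamb, T. Gee, D. Geraghty, R. Taylor, *Potential automorphy and change of weight*, Ann. of Math. (2014).
- [BLL] R. Bartlett, B. Le Hung, B. Levin, *Resolutions of spaces of crystalline representations and modularity*, arXiv:2604.17466.
- [BM] C. Breuil, A. Mézard, *Multiplicités modulaires et représentations de $\mathrm{GL}_2(\mathbf Z_p)$ et de $\mathrm{Gal}(\overline{\mathbf Q}_p/\mathbf Q_p)$ en $\ell=p$*, Duke Math. J. (2002).
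- [BS] B. Bhatt, P. Scholze, *Prismatic $F$-crystals and crystalline Galois representations*, arXiv:2106.14735.
- [CEGS] A. Caraiani, M. Emerton, T. Gee, D. Savitt, *The geometric Breuil–Mézard conjecture for two-dimensional potentially Barsotti–Tate Galois representations*, Algebra Number Theory (2025).
- [DL] H. Du, T. Liu, *A prismatic approach to $(\varphi,\hat G)$-modules and $F$-crystals*, arXiv:2107.12240.
- [EdG] D. Edidin, W. Graham, *Equivariant intersection theory*, Invent. Math. (1998); *Localization in equivariant intersection theory and the Bott residue formula*, Amer. J. Math. (1998); *Riemann–Roch for equivariant Chow groups*, Duke Math. J. (2000).
- [EG] M. Emerton, T. Gee, *Moduli stacks of étale $(\varphi,\Gamma)$-modules and the existence of crystalline lifts*, Ann. of Math. Studies 215.
- [EG′] M. Emerton, T. Gee, *"Scheme-theoretic images" of morphisms of stacks*, Algebr. Geom. (2021).
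- [EGPZ] M. Emerton, T. Gee, L. Pan, X. Zhu, *Prescribed lifts of 2-dimensional representations*, arXiv:2606.25485.
- [FL] T. Feng, B. Le Hung, *Mirror symmetry and the Breuil–Mézard conjecture*, arXiv, 2023.
- [Fu] W. Fulton, *Intersection theory*, 2nd ed., Springer.
- [G] *On some new cases of the Breuil–Mézard conjecture for $\check G$-crystalline representations*, arXiv:2612.15926.
- [GK] T. Gee, M. Kisin, *The Breuil–Mézard conjecture for potentially Barsotti–Tate representations*, Forum Math. Pi (2014).
- [GMW] H. Gao, Y. Min, Y. Wang, *Hodge–Tate prismatic crystals and Sen theory*, arXiv:2311.07024.
- [J] Y. Jiang, *Classicality for Hilbert modular forms*, arXiv:2605.18426.
- [K1] M. Kisin, *Potentially semi-stable deformation rings*, J. Amer. Math. Soc. (2008).
- [K2] M. Kisin, *The Fontaine–Mazur conjecture for $\mathrm{GL}_2$*, J. Amer. Math. Soc. (2009).
- [KY] T. Koshikawa, Z. Yao, *Logarithmic prismatic cohomology II*, arXiv:2306.00364.
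- [LLLM] D. Le, B. Le Hung, B. Levin, S. Morra, *Local models for Galois deformation rings and applications*, Invent. Math. (2023).
- [PR] G. Pappas, M. Rapoport, *$\Phi$-modules and coefficient spaces*, Moscow Math. J. (2009).
- [Sn] A. Snowden, *On two dimensional weight two odd representations of totally real fields*, arXiv:0905.4266.
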